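\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\RS}{\mathcal R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Hess}{\operatorname{Hess}}

\title{Natural boundaries in complex time for the H\'enon--Heiles system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the early 1980s Chang, Tabor and Weiss found numerical evidence that the solutions of the H\'enon--Heiles system, continued to complex time, run into natural boundaries. We prove that this happens for every solution, real or complex, except those moving on three invariant lines, which are meromorphic. For an open set of solutions the whole Riemann surface lies over a bounded part of the time plane. We also prove that a travelling wave of the Kuramoto--Sivashinsky equation is either meromorphic or has a natural boundary. The proofs rest on the contraction of the time scale along the gradient lines of a weighted norm.
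\end{abstract}

\section{Introduction}

Let $X$ be a polynomial vector field on $\C^n$. A solution of $z'=X(z)$ can be continued analytically in the time $t$ until it escapes to infinity, and one would like to know what kind of obstacle it then meets. For the classical integrable systems the obstacles are poles or algebraic branch points, and one simply goes around them. It has been known since Halphen and Chazy~\cite{Chazy} that a solution may also be stopped by a whole curve. In their examples the reason is a Fuchsian group hidden in the equation, and the curve is its limit set.

It has long been believed that such curves also occur in chaotic systems, where no group is in sight. The standard test case is the system of H\'enon and Heiles~\cite{HH}, which describes the motion of a particle in the potential
\[ V(x,y)=\tfrac12(x^2+y^2)+x^2y-\tfrac13y^3 . \]
Its equations are
\begin{equation}\label{eq:HH}
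x''=-x-2xy,\qquad y''=-y-x^2+y^2 .
\end{equation}
Chang, Tabor and Weiss~\cite{CTW}, following a first study with Corliss~\cite{CTWC}, located the complex singularities of its solutions numerically. They saw each singularity give birth to two spirals of new ones, and concluded that the solutions have a natural boundary. The picture was developed in~\cite{CGTW,Yoshida}. Thual and Frisch~\cite{TF} reached a similar conclusion for steady solutions of the Kuramoto--Sivashinsky equation.

To our knowledge these conclusions have not been proved. What is known is that~\eqref{eq:HH} is not integrable~\cite{Ziglin}, and that it has singular solutions given by convergent generalized power series~\cite{Melkonian}; see~\cite{VS} for the comparable results on the Lorenz system. Such series describe one singularity at a time. Moreover the solutions have infinitely many sheets, so that a crowded picture in the $t$-plane need not represent an obstacle on any of them (see also the discussion in~\cite{BC}).

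Our approach shares the theme of contraction with the work of Calsamiglia, Deroin, Frankel and Guillot~\cite{CDFG} on holonomy maps of algebraic foliations, continued in~\cite{AH}. They obtain large singular sets without computing any local expansion. Instead they build a family of paths along which the dynamics contracts, so that the independent variable converges along all of them while the function has no limit. Their natural boundaries come from a special transversal, the \emph{diagonal}, through which pass leaves that are discs. A similar picture appears here, with time as the independent variable. What contracts is the time scale of a solution, which shrinks as its amplitude grows. The analogue of the diagonal is the set of points where the amplitude is minimal along the solutions.

To produce the paths we follow the gradient of a norm along the solutions, and we show that at large amplitude the only critical points of this norm are minima. This device is borrowed from Alvarez and Deroin~\cite{AD}, who used it for the homogeneous Jouanolou field in their proof that the Jouanolou foliation of degree two is structurally stable. Steepest paths towards infinity were also used to estimate escape times by Rebelo and Reis~\cite{RR}. The new points here are an inequality showing that the device applies to~\eqref{eq:HH}, and an argument showing that the resulting curves of singularities collapse to points only for the obvious solutions.

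\subsection{Statement of results}

Given a germ of solution of $z'=X(z)$, let $\RS$ be the set of all the germs obtained from it by analytic continuation. This is a connected Riemann surface, equipped with a local biholomorphism $t:\RS\to\C$ and a holomorphic map $z:\RS\to\C^n$. A \emph{singularity} is given by a path $\gamma:[0,1]\to\C$ that lifts to $\RS$ on $[0,1)$ but not on $[0,1]$. Its \emph{neighbourhood} of radius $\varepsilon$ is the connected component of $\{|t-\gamma(1)|<\varepsilon\}\subset\RS$ that contains the end of the lifted path.

Since the solutions are multivalued, a natural boundary has to be defined on $\RS$. We say that the solution has a \emph{natural boundary} in an open set $U\subset\RS$ if there is a continuous injective map $\iota:[0,1]\times[0,1)\to U$ such that
\begin{enumerate}
\item $|z(\iota(\theta,s))|\to\infty$ as $s\to1$, uniformly in $\theta$;
\item $t\circ\iota$ extends continuously to $[0,1]\times[0,1]$, and the extension is not constant on the side $[0,1]\times\{1\}$.
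\end{enumerate}
Thus a piece of $\RS$ is bordered by a non-constant continuous curve of the time plane, and every path in this piece that tends to a point of the border ends at a singularity. When $t\circ\iota$ is injective this is the usual notion. In general the border is a true arc in a uniformizing coordinate (Lemma~\ref{lem:arc}). A meromorphic solution has no natural boundary, nor does any solution whose singularities lie over a totally disconnected set.

The three lines $x=0$ and $x=\pm\sqrt3\,y$ are invariant by~\eqref{eq:HH}. The solutions that move on them are elliptic functions or degenerate elliptic functions. Our main result says that there are no other exceptions.

\begin{theorem}\label{thm:all}
Consider a solution of~\eqref{eq:HH}, with real or complex initial data, that is not contained in one of the lines $x=0$, $x=\pm\sqrt3\,y$. Then it has singularities, and it has a natural boundary in every neighbourhood of each of them.
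\end{theorem}

This applies in particular to the bounded real orbits, whether periodic, quasiperiodic or chaotic. One may still ask whether the boundary can be bypassed by a detour through other sheets. For an open set of solutions no detour helps:

\begin{theorem}\label{thm:bounded}
For every $E>0$ there are constants $A,B>0$ with the following property. Let $(x_0,y_0)\in\C^2$ satisfy $|V(x_0,y_0)|<E$ and $|x_0|^2+|y_0|^2>A$. Consider the solution of~\eqref{eq:HH} released from rest at $(x_0,y_0)$ at time $0$, or any solution whose initial data are close enough to these. Then $\RS$ is biholomorphic to the unit disc, the map $(x,y,x',y'):\RS\to\C^4$ is proper, and
\[ |t|\le B\,\big(|x_0|^2+|y_0|^2\big)^{-1/4}\quad\text{on all of }\RS . \]
\end{theorem}

So these solutions cannot be continued along \emph{any} path that leaves a small disc. Since the real curves $V=\mathrm{const}$ are unbounded, there are real solutions of this kind at every real energy. We do not know whether the boundaries of Theorem~\ref{thm:all} can ever be bypassed. We also make no claim about their Hausdorff dimension, beyond the fact that it is at least one.

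The travelling waves of the Kuramoto--Sivashinsky equation, with or without dispersion, satisfy after one integration and an affine change of the unknown an equation of the form
\begin{equation}\label{eq:KS}
u'''+c_2u''+c_1u'=u^2+c_0 .
\end{equation}
Its meromorphic solutions were classified by Eremenko~\cite{Eremenko}. The next result describes all the others, and confirms the natural boundary reported in~\cite{TF}.

\begin{theorem}\label{thm:KS}
Let $c_0,c_1,c_2\in\C$.
\begin{enumerate}
\item Every singularity of a solution of~\eqref{eq:KS} either is a pole or has a natural boundary in each of its neighbourhoods. Every solution either is meromorphic in $\C$ or has a natural boundary.
\item There are $A,B>0$ such that, if $|u_0|>A$, the solution with $(u,u',u'')=(u_0,0,0)$ at time $0$, and every nearby solution, has for Riemann surface a disc on which $|t|\le B|u_0|^{-1/3}$.
\end{enumerate}
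\end{theorem}

\subsection{Organization of the paper}

Section~\ref{s:general} treats a general class of weighted systems subject to a convexity condition. In Section~\ref{s:HH} we verify the condition for~\eqref{eq:HH} and prove Theorems~\ref{thm:all} and~\ref{thm:bounded}. Section~\ref{s:KS}, which does not depend on Section~\ref{s:HH}, contains the proof of Theorem~\ref{thm:KS}.

\section{Solutions of large amplitude}\label{s:general}

\subsection{A convexity condition}

Fix positive integer weights $k_1,\dots,k_n$, and put $\delta_sz=(s^{k_1}z_1,\dots,s^{k_n}z_n)$ for $s\in\C^*$. We consider a polynomial field $X=X_0+X_1$, where the $i$-th component of $X_0$ is weighted homogeneous of degree $k_i+1$ and the $i$-th component of $X_1$ has weighted degree at most $k_i$.

Write $\langle z,w\rangle=\sum z_i\bar w_i$, and fix a sphere $\Sigma=\{|z|^2=K\}$. The \emph{amplitude} $N(z)$ of $z\ne0$ is the positive number such that $\delta_{1/N(z)}z\in\Sigma$, that is,
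\begin{equation}\label{eq:N}
\sum_i |z_i|^2N^{-2k_i}=K .
\end{equation}
Set $N(0)=0$. The function $N$ is continuous, proper, smooth away from the origin, and $N(\delta_sz)=|s|N(z)$.

Let $M\subset\C^n$ be a union of solution curves. Let $\Sigma_M\subset\Sigma$ be the set of limit points of $\delta_{1/N(z)}z$ as $z\to\infty$ in $M$. Throughout this section we assume:
\begin{quote}
(C) If $z\in\Sigma_M$ and $\langle X_0(z),z\rangle=0$, then
\[ \big|\langle DX_0(z)X_0(z),z\rangle\big|<|X_0(z)|^2 . \]
\end{quote}

Let $\RS$ be the Riemann surface of a solution with values in $M$. We regard $N$ as a function on $\RS$ and set $\varphi=\log N$. Lengths, gradients and Hessians on $\RS$ refer to the flat metric $|dt|$. All the constants in the next two lemmas depend only on $X$, $M$ and $K$.

We will often use the following consequence of Cauchy's existence theorem. The solutions with initial data in a given compact set exist on a disc of fixed radius. Hence \emph{a path can be lifted to $\RS$ as long as $N$ stays bounded, and $N\to\infty$ along a path that ends at a singularity.}

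\begin{lemma}\label{lem:hess}
There are $R_0\ge1$, $C>0$ and $0<c\le1/2$ such that, at every point of $\RS$ where $N\ge R_0$:
\begin{enumerate}
\item $|\nabla\varphi|\le CN$, or equivalently $|\nabla(1/N)|\le C$;
\item if $|\nabla\varphi|\le cN$, then both eigenvalues of $\Hess\varphi$ are at least $cN^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a point of $\RS$ over the time $t_0$, with amplitude $\rho\ge1$. The curve $\hat z(s)=\delta_{1/\rho}\,z(t_0+s/\rho)$ starts on $\Sigma$ and is a solution of the field
\[ X^\rho=\rho^{-1}\,\delta_{1/\rho}\circ X\circ\delta_\rho . \]
This field is a polynomial in $z$ and $1/\rho$, and it reduces to $X_0$ when $1/\rho=0$. Consequently the gradient and the Hessian of $\log N(\hat z(s))$ at $s=0$ are continuous functions of $(\hat z(0),1/\rho)\in\Sigma\times[0,1]$. They are equal to $\nabla\varphi/\rho$ and $\Hess\varphi/\rho^2$. This gives the first statement.

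If the second one failed for all $R_0$ and $c$, compactness would give a solution $\hat z$ of $X_0$, with $z=\hat z(0)\in\Sigma_M$, such that $\log N(\hat z(s))$ has at $s=0$ a critical point whose Hessian is not positive definite. Near $\Sigma$, the function $|\cdot|^2-K$ is the product of $\log N$ by a smooth positive function. So $|\hat z(s)|^2$ would have a critical point of the same kind. But
\[ |\hat z(s)|^2=K+2\re\big(s\langle X_0,z\rangle\big)+|s|^2|X_0|^2+\re\big(s^2\langle DX_0\,X_0,z\rangle\big)+O(|s|^3), \]
where $X_0$ and $DX_0$ are evaluated at $z$. By (C), the quadratic part is positive definite whenever the linear part vanishes. This is a contradiction.
\end{proof}

\subsection{Contraction along gradient lines}

By a \emph{gradient line} we mean a maximal forward trajectory of $\nabla\varphi/|\nabla\varphi|$.

\begin{lemma}\label{lem:length}
Let $L=2+1/c$. The gradient line issued from a non-critical point of amplitude $\rho\ge R_0$ has length at most $L/\rho$, and $N\to\infty$ along it.
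\end{lemma}

\begin{proof}
Parametrize the line by arc length, let $e$ be its unit tangent vector, and put $G=|\nabla\varphi|/N$. The amplitude increases along the line, and
\[ (1/N)'=-G,\qquad G'=\frac{\Hess\varphi(e,e)}{N}-G^2N . \]
Wherever $G\le c$, Lemma~\ref{lem:hess} gives $G'\ge(c-c^2)N\ge c\rho/2$. Hence the set where $G<c$ is an initial segment of length at most $2/\rho$, on which $G$ increases. After this segment we have $(1/N)'\le-c$, so the remaining length is at most $1/(c\rho)$.

If $N$ were bounded along the line, the line would converge to a point of $\RS$. This point would not be critical, since $G$ is bounded below by a positive constant. So the line would not be maximal.
\end{proof}

Let $\RS'$ be the set of non-critical points of $\{N>R_0\}$, and let $F_s$ be the flow of $\nabla\varphi/|\nabla\varphi|^2$ on $\RS'$. It is defined for all $s\ge0$ and multiplies $N$ by $e^s$. By Lemma~\ref{lem:length}, the \emph{escape time}
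\[ \Theta(\zeta)=\lim_{s\to\infty}t(F_s\zeta) \]
exists for every $\zeta\in\RS'$, and
\begin{equation}\label{eq:theta}
|\Theta(\zeta)-t(F_s\zeta)|\le \frac{Le^{-s}}{N(\zeta)}\qquad(s\ge0).
\end{equation}
The convergence is uniform, so $\Theta$ is continuous. It is constant on gradient lines. This gives a way of finding natural boundaries:
\begin{quote}
($*$) If $\sigma:[0,1]\to\RS'$ is an embedded arc in a level curve of $N$, and $\Theta\circ\sigma$ is not constant, then $\iota(\theta,s)=F_{s/(1-s)}(\sigma(\theta))$ defines a natural boundary.
\end{quote}

Note also that \emph{every non-constant solution in $M$ has a singularity}. Indeed, if $N\le R_0$ on $\RS$, the solution is entire and bounded. Otherwise $\RS'$ is not empty, because the critical points in $\{N>R_0\}$ are isolated, and any gradient line in $\RS'$ ends at a singularity.

\subsection{Solutions with a minimum}

\begin{proposition}\label{prop:disc}
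Suppose that $\varphi$ has a critical point $\zeta_0$ with $N(\zeta_0)>R_0$. Then $\zeta_0$ is a non-degenerate minimum and is the only critical point of $\varphi$. The surface $\RS$ is biholomorphic to the unit disc, $z:\RS\to\C^n$ is proper, and
\[ |t-t(\zeta_0)|\le L/N(\zeta_0)\quad\text{on }\RS . \]
\end{proposition}

\begin{proof}
The point $\zeta_0$ is a non-degenerate minimum by Lemma~\ref{lem:hess}. For small $\varepsilon>0$, the component $\Delta$ of $\{\varphi\le\varphi(\zeta_0)+\varepsilon\}$ that contains $\zeta_0$ is a closed disc with no other critical point. The map $(\zeta,s)\mapsto F_s\zeta$ is an injective immersion of $\partial\Delta\times[0,\infty)$ into $\RS'$. Hence
\[ U=\Delta\cup\bigcup_{s\ge0}F_s(\partial\Delta) \]
is open in $\RS$ and homeomorphic to a plane.

For every $b$ the set $U\cap\{N\le b\}$ is compact, so $U$ is also closed in $\RS$. Therefore $U=\RS$, and $N$ is proper on $\RS$. By Lemma~\ref{lem:length}, every value of $t$ is within $L/N(\zeta_0)$ of $t(\Delta)$. Letting $\varepsilon\to0$ gives the bound. Finally, a simply connected surface with a non-constant bounded holomorphic function is a disc.
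\end{proof}

For the homogeneous field $X_0$, the set of these minima, taken modulo the scalings $\delta_s$, is the analogue of the diagonal of~\cite{CDFG}.

\subsection{The neighbourhood of a singularity}

We now examine what happens when the escape time is locally constant. Let $D$ be the diagonal matrix with entries $k_1,\dots,k_n$. We assume from now on that the equation
\begin{equation}\label{eq:balance}
DY+X_0(Y)=0
\end{equation}
has finitely many solutions. Its non-zero solutions are called \emph{balances}.

\begin{proposition}\label{prop:alt}
Consider a singularity over $t_0$, and put $\tau=t-t_0$. Suppose that some neighbourhood of this singularity contains no natural boundary. Then there is $\varepsilon_1>0$ such that the solution can be continued, from the end of the path that defines the singularity, along every path in $0<|\tau|<\varepsilon_1$. The function
\[ Y(\omega)=\delta_\tau z,\qquad \tau=e^\omega, \]
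is holomorphic and bounded on the half-plane $\re\omega<\log\varepsilon_1$, and it converges uniformly to a balance as $\re\omega\to-\infty$.
\end{proposition}

\begin{proof}
Let $U$ be a neighbourhood of the singularity, of radius $\varepsilon$, that contains no natural boundary. Choose $R>R_0$ such that $L/R<\varepsilon/2$ and such that $\{N>R\}$ contains no critical point of $\varphi$. This is possible by Proposition~\ref{prop:disc}. Let $W\subset U$ be the component of $\{N>R,\ |\tau|<\varepsilon/2\}$ that contains the end of the lifted path.

\medskip
\noindent\emph{An upper bound for the amplitude.} The gradient lines issued from $W$ have length less than $\varepsilon/2$, so they stay in $U$. By ($*$), the function $\Theta$ is constant on every arc of a level curve in $W$. It is also constant along gradient lines, so it is locally constant, hence constant, on $W$. Along the lifted path $N\to\infty$ and $t\to t_0$, so~\eqref{eq:theta} shows that the constant is $t_0$. Using~\eqref{eq:theta} again,
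\begin{equation}\label{eq:upper}
N|\tau|\le L\quad\text{on }W .
\end{equation}
In particular $|\tau|\le L/R<\varepsilon/2$ on the closure of $W$. Thus $W$ is a whole component of $\{N>R\}$.

\medskip
\noindent\emph{A lower bound for the amplitude.} Put $R_1=\max(2R,4CLR)$. We claim that there is no point $\zeta\in W$ with $\tau(\zeta)=0$ and $N(\zeta)\ge R_1$.

Suppose there is one, and lift from $\zeta$ a radius of the disc $|\tau|<1/(2CR)$. Since $|\nabla(1/N)|\le C$, the lift stays in $\{N>R\}$, hence in $W$, as long as it exists. By~\eqref{eq:upper} it exists along the whole radius. So the germ $\zeta$ extends to a holomorphic solution on this disc. The gradient line issued from $\zeta$ has length at most $L/R_1\le1/(4CR)$. It therefore lies on this single-valued branch, over a compact subset of the disc. Then $N$ is bounded along it, which contradicts Lemma~\ref{lem:length}. The claim is proved.

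Next let $\zeta\in W$ have amplitude $\rho\ge2R_1$, and suppose that $|\tau(\zeta)|<1/(2C\rho)$. Along the lift of the segment from $\tau(\zeta)$ to $0$ we have $|1/N-1/\rho|<1/(2\rho)$, that is, $2\rho/3<N<2\rho$. So the segment lifts in $W$, and its endpoint contradicts the claim. We conclude that
\begin{equation}\label{eq:lower}
N|\tau|\ge \frac1{2C}\quad\text{on }W\cap\{N\ge2R_1\}.
\end{equation}

\medskip
\noindent\emph{Continuation around $t_0$.} Let $\varepsilon_1=1/(8CR_1)$. Start from a point near the end of the lifted path, where $N>2R_1$, and lift any path contained in $0<|\tau|<\varepsilon_1$. As long as $N\ge2R_1$, inequality~\eqref{eq:lower} gives $N>4R_1$. By continuity the lift never leaves $W\cap\{N>2R_1\}$, and by~\eqref{eq:upper} it exists along the whole path. Thus $Y$ is holomorphic on the half-plane, and
\[ \frac1{2C}\le N(Y)=|\tau|N(z)\le L . \]

The function $Y$ satisfies
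\begin{equation}\label{eq:Y}
\frac{dY}{d\omega}=DY+X_0(Y)+e^\omega P(e^\omega,Y),
\end{equation}
where $P$ is a polynomial map determined by $X_1$. Since $Y$ is bounded on a half-plane, Cauchy's estimates show that $dY/d\omega\to0$ uniformly as $\re\omega\to-\infty$. Hence $DY+X_0(Y)\to0$ uniformly. The solutions of~\eqref{eq:balance} are finite in number, half-planes are connected, and $Y$ stays away from $0$. So $Y$ converges uniformly to one balance.
\end{proof}

Boundedness on a whole half-plane is a strong constraint when the linearization of~\eqref{eq:Y} has non-real eigenvalues. We will use it through the following lemma.

\begin{lemma}\label{lem:linear}
Let $J$ be a diagonalizable matrix with no eigenvalue in $[0,\infty)$. Let $d$ be a bounded holomorphic vector function on a left half-plane such that $d'=(J+o(1))\,d$, uniformly as $\re\omega\to-\infty$. Then $d\equiv0$.
\end{lemma}

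\begin{proof}
We may assume that $J$ is diagonal, with eigenvalues $\lambda_j$. For each $j$ choose $v_j\in\{-1,i,-i\}$ such that $\re(\lambda_jv_j)>0$. Put $f=d'-Jd$. Since $d$ is bounded,
\[ d_j(\omega)=-v_j\int_0^\infty e^{-\lambda_jv_js}f_j(\omega+v_js)\,ds . \]
The real part of $\omega+v_js$ does not increase with $s$. So, for $T$ large, the supremum of $|d|$ on $\re\omega\le-T$ is at most half of itself. Hence $d$ vanishes there, and therefore everywhere.
\end{proof}

\subsection{Natural boundaries in a uniformizing coordinate}

The next lemma justifies the terminology. It is not needed in the proofs of the theorems, and it does not use (C).

\begin{lemma}\label{lem:arc}
Let $\iota$ define a natural boundary. There are a biholomorphism $\psi:\D\to\iota((0,1)^2)$ and an open arc $I\subset\partial\D$ such that $t\circ\psi$ is bounded and $|z\circ\psi|$ tends to infinity at every point of $I$.
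\end{lemma}

\begin{proof}
The set $\iota((0,1)^2)$ is open by invariance of domain. It is simply connected and $t$ is bounded on it, so $\psi$ exists.

For $0<\theta<1$, the curve $s\mapsto\psi^{-1}(\iota(\theta,s))$ tends to $\partial\D$ as $s\to1$, and the non-constant bounded function $t\circ\psi$ has a limit along it. By the classical theorems of Koebe and Lindel\"of~\cite{CL}, the curve ends at a single point of $\partial\D$, and the limit depends only on that point.

Choose $\theta_1<\theta_2$ in $(0,1)$ for which the limits differ. The two corresponding curves, restricted to $s\ge1/2$ and joined along $s=1/2$, form a crosscut of $\D$ with distinct endpoints. One side of it corresponds to $(\theta_1,\theta_2)\times(1/2,1)$. Let $I$ be the open arc of $\partial\D$ on that side. As a point of $\D$ approaches $I$, its coordinate $s$ tends to $1$, and so $|z\circ\psi|\to\infty$.
\end{proof}

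\section{The H\'enon--Heiles system}\label{s:HH}

Put $\xi=y+ix$ and $\eta=y-ix$. These are independent complex coordinates. System~\eqref{eq:HH} becomes
\begin{equation}\label{eq:xieta}
\xi'=p,\qquad\eta'=q,\qquad p'=\eta^2-\xi,\qquad q'=\xi^2-\eta,
\end{equation}
and its energy is
\[ H=\tfrac12pq-\tfrac16(\xi^3+\eta^3)+\tfrac12\xi\eta . \]
For $j^3=1$, the map $(\xi,\eta,p,q)\mapsto(j\xi,j^2\eta,jp,j^2q)$ is a symmetry. The three invariant lines are the images of $\xi=\eta$ under these maps, and they contain all the equilibria.

We give $z=(\xi,\eta,p,q)$ the weights $(2,2,3,3)$, so that $X_0=(p,q,\eta^2,\xi^2)$. We take $M=\{|H|<E\}$ and $K=3$. On $M$ the part of weight $6$ of $H$ is $O(N^4)$, so
\[ \Sigma_M\subset\{3pq=\xi^3+\eta^3\}. \]

\subsection{The convexity condition}

Condition (C) is the content of the following proposition.

\begin{proposition}\label{prop:HH}
Suppose that $|\xi|^2+|\eta|^2+|p|^2+|q|^2=3$ and that
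\begin{equation}\label{eq:constraints}
3pq=\xi^3+\eta^3,\qquad p\bar\xi+q\bar\eta+\eta^2\bar p+\xi^2\bar q=0 .
\end{equation}
Then $Z=\eta^2\bar\xi+\xi^2\bar\eta+2\eta q\bar p+2\xi p\bar q$ satisfies
\[ |Z|<|p|^2+|q|^2+|\xi|^4+|\eta|^4 . \]
\end{proposition}

We set
\[ a=|\xi|,\qquad b=|\eta|,\qquad m=ab,\qquad r=2|pq| . \]
The four terms of $Z$ have moduli $mb$, $ma$, $rb$ and $ra$, and the triangle inequality is not sufficient. The point is that~\eqref{eq:constraints} forces the last two terms to oppose the first two.

\begin{lemma}\label{lem:angles}
If~\eqref{eq:constraints} holds, then
\[ |Z|^2\le(a+b)^2\max(m,r)^2+(a-b)^2(m+r)^2 . \]
\end{lemma}

\begin{proof}
If $m=0$ or $r=0$, the triangle inequality gives $|Z|\le(a+b)\max(m,r)$. So assume $\xi\eta pq\neq0$, and put
\[ g=\frac p\xi,\qquad h=\frac q\eta,\qquad\lambda=\frac{\xi^3}{pq},\qquad\mu=\frac{\eta^3}{pq} . \]
The relations~\eqref{eq:constraints} read
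\begin{equation}\label{eq:gh}
\lambda+\mu=3,\qquad g\,(a^2+|q|^2\lambda)+h\,(b^2+|p|^2\mu)=0 .
\end{equation}
Keeping the terms of $Z$ in the same order, we have
\begin{equation}\label{eq:Zgh}
\frac Z{gh}=a^2\mu+b^2\lambda+2|p|^2\mu\,\frac hg+2|q|^2\lambda\,\frac gh .
\end{equation}

After conjugating all the variables if necessary, we may assume $\im\lambda\ge0$. Let $\alpha$ and $\beta$ be the angles at $0$ and at $3$ of the possibly flat triangle with vertices $0$, $3$, $\lambda$. Then
\[ \arg\lambda=\alpha,\qquad\arg\mu=-\beta,\qquad\alpha,\beta\ge0,\qquad\alpha+\beta\le\pi . \]
Neither of the two brackets in~\eqref{eq:gh} vanishes. Otherwise both would, and $\lambda$ and $\mu$ would both be negative. The first bracket has argument in $[0,\alpha]$, and the second has argument in $[-\beta,0]$. Hence
\[ \arg(h/g)=\pi+\kappa\quad\text{for some }\kappa\in[0,\alpha+\beta]. \]

Put $\gamma=(\alpha+\beta)/2$, $\nu=(\alpha-\beta)/2$ and $\chi=\kappa-\gamma$, so that $|\chi|\le\gamma\le\pi/2$. The four terms in~\eqref{eq:Zgh} have arguments
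\[ \nu-\gamma,\qquad\nu+\gamma,\qquad\pi+\nu+\chi,\qquad\pi+\nu-\chi . \]
It follows that $|Z|=|mb\,e^{-i\gamma}+ma\,e^{i\gamma}-rb\,e^{i\chi}-ra\,e^{-i\chi}|$, that is,
\[ |Z|^2=(a+b)^2(m\cos\gamma-r\cos\chi)^2+(a-b)^2(m\sin\gamma+r\sin\chi)^2 . \]
Both cosines lie in $[0,1]$, so $|m\cos\gamma-r\cos\chi|\le\max(m,r)$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:HH}]
Put $s=a^2+b^2\in[0,3]$, so that $(a\pm b)^2=s\pm2m$ and $|p|^2+|q|^2=3-s$. Since $(m+r)^2\le\max(m,r)^2+3mr$, Lemma~\ref{lem:angles} gives
\begin{equation}\label{eq:Zbound}
|Z|^2\le2s\max(m,r)^2+3mr\,(s-2m).
\end{equation}
On the other side, let $S=3-s+s^2/2$. We have
\[ |p|^2+|q|^2+a^4+b^4=S+\tfrac12(s-2m)(s+2m). \]
Moreover $S\ge3-s\ge r$ and $s+2m\ge4m$. Hence
\begin{equation}\label{eq:Rbound}
\big(|p|^2+|q|^2+a^4+b^4\big)^2\ge S^2+4mr\,(s-2m).
\end{equation}
By~\eqref{eq:Zbound} and~\eqref{eq:Rbound}, it is enough to prove that $\sqrt{2s}\,\max(m,r)<S$. This is clear for $s=0$. For $s>0$ we use $\sqrt{2s}\le1+s/2$.

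Since $m\le s/2$,
\[ S-\sqrt{2s}\,m\ge S-\frac s2-\frac{s^2}4=\frac{(s-3)^2+3}{4}>0 . \]
Next, we have $r<s$. Indeed, for $s\le2$ the first relation in~\eqref{eq:constraints} gives $r\le\frac23(a^3+b^3)\le\frac23s^{3/2}<s$, while for $s\ge2$ we have $r\le3-s\le1$. Therefore
\[ \sqrt{2s}\,r\le r+\frac{sr}2<3-s+\frac{s^2}2=S . \qedhere \]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:all}}

Choose $E$ larger than the modulus of the energy of the solution, so that Section~\ref{s:general} applies. The solution is not constant, since the equilibria lie on the three lines. It therefore has singularities.

Equation~\eqref{eq:balance} reads
\[ Y_3=-2Y_1,\qquad Y_4=-2Y_2,\qquad Y_2^2=6Y_1,\qquad Y_1^2=6Y_2 . \]
So there are three balances, given by $(Y_1,Y_2)=(6j,6j^2)$ with $j^3=1$.

Suppose that some neighbourhood of some singularity contains no natural boundary. By Proposition~\ref{prop:alt}, the function $Y=(\tau^2\xi,\tau^2\eta,\tau^3p,\tau^3q)$ is bounded on a left half-plane of the variable $\omega=\log\tau$ and converges to a balance. After applying a symmetry we may assume that $Y_1$ and $Y_2$ both tend to $6$.

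Put $d=(Y_1-Y_2,\,Y_3-Y_4)$. From~\eqref{eq:xieta},
\[ \frac{d}{d\omega}\begin{pmatrix}d_1\\ d_2\end{pmatrix}=\begin{pmatrix}2&1\\-(Y_1+Y_2+e^{2\omega})&3\end{pmatrix}\begin{pmatrix}d_1\\ d_2\end{pmatrix}. \]
As $\re\omega\to-\infty$, the matrix converges uniformly to a matrix with characteristic polynomial $\lambda^2-5\lambda+18$. Its eigenvalues $(5\pm i\sqrt{47})/2$ are distinct and not real. By Lemma~\ref{lem:linear}, $d\equiv0$. Thus $\xi\equiv\eta$, and the solution lies on one of the three lines, contrary to the hypothesis. \qed

\subsection{Proof of Theorem~\ref{thm:bounded}}

Differentiating~\eqref{eq:N} shows that a point of $\RS$ is critical for $\varphi$ exactly when
\begin{equation}\label{eq:critical}
\sum_i z_i'\,\bar z_i\,N^{-2k_i}=0 .
\end{equation}
When $p=q=0$, every term of this sum vanishes. So the solution released from rest has a critical point at time $0$. Its energy is $V(x_0,y_0)$, so it lies in $M$. Its initial amplitude $\rho$ is given by
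\[ 3\rho^4=|\xi|^2+|\eta|^2=2\big(|x_0|^2+|y_0|^2\big). \]
Choose $A$ large enough to ensure $\rho>R_0$. Then Proposition~\ref{prop:disc} applies.

The critical point is non-degenerate and $M$ is open. So every solution with sufficiently close initial data lies in $M$ and has a critical point close to time $0$, with amplitude close to $\rho$. Proposition~\ref{prop:disc} applies to these solutions too, and gives $|t|\le2L/\rho$ on their Riemann surfaces. \qed

\medskip

Proposition~\ref{prop:HH} is a strict inequality on a compact set, and it involves only the cubic part of $V$. Hence Theorem~\ref{thm:bounded} holds, with the same proof, for every cubic potential whose homogeneous part of degree three is close enough to $x^2y-y^3/3$, whatever its terms of lower degree.

\section{Travelling waves of the Kuramoto--Sivashinsky equation}\label{s:KS}

We write~\eqref{eq:KS} as a system for $z=(u,v,w)=(u,u',u'')$, with weights $(3,4,5)$. Then $X_0=(v,w,u^2)$ and $X_1=(0,0,c_0-c_1v-c_2w)$. We take $M=\C^3$ and $K=1$.

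\subsection{The convexity condition}

\begin{proposition}\label{prop:KS}
Suppose that $|u|^2+|v|^2+|w|^2=1$ and that $v\bar u+w\bar v+u^2\bar w=0$. Then $Z=w\bar u+u^2\bar v+2uv\bar w$ satisfies
\[ |Z|<|v|^2+|w|^2+|u|^4 . \]
\end{proposition}

\begin{proof}
Put $a=|u|^2$, $b=|v|^2$, $e=|w|^2$, and
\[ T_1=v\bar u,\qquad T_2=w\bar v,\qquad T_3=u^2\bar w . \]
Thus $|T_1|^2=ab$, $|T_2|^2=be$ and $|T_3|^2=a^2e$. Expanding the square,
\[ |Z|^2=ae+a^2b+4abe+2\re(T_1\bar T_3)+4a\re(T_2\bar T_1)+4\re(T_3\bar T_2). \]
Since $T_1+T_2+T_3=0$, we have $2\re(T_i\bar T_j)=|T_k|^2-|T_i|^2-|T_j|^2$ whenever $\{i,j,k\}=\{1,2,3\}$. Substituting,
\[ |Z|^2=a(1-a)\big(b+(1-2a)e\big)+(2a-1)be . \]
The first term is at most $a(1-a)\le1/4$, and the second is at most $be\le1/4$. So $|Z|^2\le1/2$. On the other hand $b+e+a^2=1-a+a^2\ge3/4$, and $(3/4)^2>1/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:KS}}

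By Proposition~\ref{prop:KS}, condition (C) holds. The only balance is $(-60,180,-720)$. The linearization of $DY+X_0(Y)$ at this point is
\[ J=\begin{pmatrix}3&1&0\\0&4&1\\-120&0&5\end{pmatrix}. \]
Its characteristic polynomial is $(\lambda+1)(\lambda^2-13\lambda+60)$, so its eigenvalues are $-1$ and $(13\pm i\sqrt{71})/2$.

Consider a singularity with a neighbourhood that contains no natural boundary, and let $Y$ be given by Proposition~\ref{prop:alt}. The right-hand side of~\eqref{eq:Y} is $2\pi i$-periodic in $\omega$. Hence the bounded function $d(\omega)=Y(\omega+2\pi i)-Y(\omega)$ satisfies $d'=(J+o(1))d$. By Lemma~\ref{lem:linear} it vanishes. So $u$ is single-valued on a punctured disc around $t_0$, and $\tau^3u\to-60$. The singularity is a pole.

Now suppose that a solution has no natural boundary, so that all its singularities are poles. Suppose that it is meromorphic on a disc of finite radius. Each point of the boundary circle is the endpoint of a path that runs inside the disc and avoids the poles. Along this path the solution either continues holomorphically or ends at a pole. In both cases it extends meromorphically to a neighbourhood of the endpoint. By compactness of the circle, it is meromorphic on a larger concentric disc. Hence it is meromorphic in $\C$. This proves the first part of the theorem.

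For the second part, note that every term of~\eqref{eq:critical} vanishes when $v=w=0$. So the solution with initial data $(u_0,0,0)$ has a critical point at time $0$, of amplitude $|u_0|^{1/3}$. If $|u_0|>R_0^3$, Proposition~\ref{prop:disc} applies to it. The critical point is non-degenerate, so the proposition also applies to all nearby solutions. \qed

\end{document}
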